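\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem*{cutoff}{Cutoff Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\st}[1]{\langle #1\rangle}
\title{Cutoffs in codimension two and the $k$-dilation of homotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that collapsing a simply connected subcomplex of dimension less than $k$ in the target does not change the least $k$-dilation of any homotopy class. For a compact simply connected target $Y$, it follows that the least $k$-dilation of a class is, up to constants, the $k$-th power of the least Lipschitz constant of its image in $Y$ modulo the $(k-1)$-skeleton. In particular, we determine which rational homotopy classes have arbitrarily small $k$-dilation, for all $k$ and in all dimensions. The proof rests on a way to cut off homotopies near a set of codimension two while barely stretching areas. The same tool gives metrics on any closed $n$-manifold with small areas and large Uryson $(n-2)$-width.
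\end{abstract}

\maketitle

This paper is about how much of the homotopy class of a map is controlled by its $k$-dilation. The $k$-dilation $\Dil_k(f)$ is the largest factor by which $f$ stretches $k$-dimensional volumes, so $\Dil_1$ is the Lipschitz constant. For a homotopy class $\alpha$, we write $\Dil_k(\alpha)$ and $\Lip(\alpha)$ for the infima over smooth maps in $\alpha$. Throughout, $X$ is a closed connected Riemannian $n$-manifold and $2\le k\le n$.

Gromov bounded rational homotopy invariants in terms of the Lipschitz constant by pulling back differential forms \cite{Gr1}. If all the forms involved have degree at least $k$, then a bound on the $k$-dilation is enough \cite{Gr2}. In \cite{G1}, Guth refined one such estimate, for maps from an ellipse to a wedge of three spheres of dimensions at least $k$, and used it to bound the $k$-dilation of maps between ellipses. These arguments only see the quotient of the target by its $(k-1)$-skeleton. We show that the $k$-dilation itself sees nothing more.

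The general constructions of maps with small $k$-dilation known to us need $k$ to be large. When $k=n\ge3$ and the target is simply connected, White showed that the least volume of a map in a homotopy class depends only on homology \cite{W}; see also \cite{M1}. Guth's h-principle \cite{G2} says that every map from $S^n$ to a sphere of lower dimension is homotopic to maps with arbitrarily small $k$-dilation if $k>(n+1)/2$. Kumanduri extended it to other manifolds \cite{K}. Its proof uses general position, which is the reason for the restriction on $k$. For smaller $k$, the constructions in \cite{G2} apply to special classes such as suspensions. Our results hold for every $k\geq 2$.

The introduction is arranged around three questions.

1. Which part of the target does the $k$-dilation see?

2. How do we build maps that ignore the other part?

3. What does the construction say about ellipses?

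Let $K$ be a finite subcomplex of a smooth triangulation of a Riemannian manifold $Y$, and let $q:Y\to Y/K$ be the quotient map. We call a continuous map $g:X\to Y/K$ smooth if it is smooth on $g^{-1}(Y\setminus K)$, and we measure $\Dil_k(g)$ on that open set.

\begin{introtheorem}
Let $Y$ be a Riemannian manifold without boundary. If $K\subset Y$ is simply connected and $\dim K<k$, then every class $\alpha\in[X,Y]$ obeys
$$\Dil_k(\alpha)=\Dil_k(q\alpha).$$
\end{introtheorem}

For example, the Hopf fibration $S^5\to\mathbb{CP}^2$ has infinite order. It becomes null-homotopic in $\mathbb{CP}^2/\mathbb{CP}^1=S^4$, because $Sq^2$ vanishes on $H^4(\mathbb{CP}^3;\mathbb{Z}_2)$. So it is homotopic to maps with arbitrarily small 3-dilation.

The hypothesis on $\pi_1(K)$ cannot be dropped. Take $Y\simeq S^1\vee S^k$ and $K=S^1$. The difference between the $k$-sphere and its translate by a generator of $\pi_1$ dies in $Y/K$. But it is non-zero in the homology of the universal cover, so its $k$-dilation is positive.

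Now let $Y$ be compact and simply connected, possibly with boundary. Let $K$ be its $(k-1)$-skeleton if $k\geq3$, and a point if $k=2$. We measure Lipschitz constants of maps to $Y/K$ in a fixed compact Riemannian manifold with boundary which is homotopy equivalent to $Y/K$.

\begin{introtheorem}
There is a constant $C=C(X,Y)$ such that every class $\alpha\in[X,Y]$ obeys
$$C^{-1}\Dil_k(\alpha)^{1/k}\le \Lip(q\alpha)\le C\bigl(\Dil_k(\alpha)^{1/k}+1\bigr).$$
\end{introtheorem}

So every question about the growth of $k$-dilation in homotopy classes is a question about Lipschitz constants, where much more is known \cite{M2,BM}. The second inequality is Gromov's argument combined with Manin's shadowing principle \cite{M2}. The first inequality is the new part. It shows that forms of degree at least $k$ give the only rational obstructions to small $k$-dilation.

\begin{cor}
A class $\alpha\in\pi_n(Y)$ has a non-zero multiple with $\Dil_k=0$ if and only if $q\alpha$ vanishes in $\pi_n(Y/K)\otimes\mathbb{Q}$.
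\end{cor}

The additive constant in Theorem 2 is needed, since some torsion classes of spheres have $\Dil_k=0$ \cite{G2}. We do not decide which torsion classes of $Y/K$ have this property.

We turn to the second question. A homotopy in $Y/K$ lifts to a homotopy in $Y$ with a singular set of codimension three in $X\times[0,1]$. The shadow of this set in $X$ has codimension two. To get around the singularities, we run the homotopy near the shadow and cut it off. An ordinary cutoff function has a huge gradient, which ruins the dilation. Our main tool says that in codimension two this loss can be avoided.

We call a submanifold \emph{framed} if it is closed, has codimension two, and has trivial normal bundle. We call a compact set \emph{thin} if it lies in a finite union of framed submanifolds.

\begin{cutoff}
Let $A\subset X$ be thin and let $\epsilon>0$. There are smooth maps $\phi:X\to X$ and $\chi:X\to[0,1]$ with these properties.

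1. $\phi$ moves each point less than $\epsilon$, and $\Dil_2(\phi)<1+\epsilon$.

2. $\chi=1$ on a neighborhood of $\phi^{-1}(A)$, and $\phi^{-1}(A)$ is thin.

3. On the support of $\chi$, the map $(\phi,\chi):X\to X\times[0,1]$ has 2-dilation less than $\epsilon$.
\end{cutoff}

In dimension three, the reason is a folding trick close to the snake map of \cite{G3} and the thick tubes of \cite{G2}. A tube $D^2(r)\times[0,r^{-2}]$ fits in a cube of bounded size. On it, the map $(x,t)\mapsto(r^2t,1-|x|/r)$ covers the unit square and has 2-dilation $r$. In dimension $n$, the available stretching has to be shared among $n-2$ directions. The same trick then gives 2-dilation $r^{2/(n-2)-1}$, which is not small for $n\ge4$.

Instead we induct on the dimension $d$ of the region that the homotopy sweeps out. We put a fine grid on this region and fold the tube in just one direction. The $d$-cubes in a column of the grid would normally be crossed in nested shells around the core of the tube. We use the extra length to cross them side by side, so that each has the whole radius of the tube to itself. What is left of the homotopy takes place in the $(d-1)$-skeleton of the grid. It is much more complicated than the original, but the induction does not depend on its complexity.

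Finally we come to ellipses. The motivation of \cite{G1} was to find the least $k$-dilation of a degree one map between ellipses with given principal axes $E_0\le\dots\le E_n$. We do not solve that problem. We do show that no lower bound can involve only the axes $E_2,\dots,E_n$ of the target. Let $E(\epsilon,L)$ be the ellipse with $E_0=E_1=\epsilon$ and $E_2=\dots=E_n=L$. The Uryson width $UW_j$ of a metric space is the infimal $w$ for which it has a continuous map to a $j$-dimensional polyhedron with all fibers of diameter at most $w$.

\begin{introtheorem}
Given $L>0$ and a class in $[X,S^n]$, for all small $\epsilon$ the class contains a map $X\to E(\epsilon,L)$ with 2-dilation less than 1. Moreover, $X$ has a metric $g$ with $UW_{n-2}(X,g)\ge L/4$ in which no surface has more area than in the original metric.
\end{introtheorem}

The question of which widths are controlled by $k$-dimensional volumes goes back to Gromov; see \cite{Gr3} and the open problems in \cite{G2}. A bound on $k$-volumes bounds the total volume, and hence $UW_{n-1}$ by \cite{G4}. Theorem 3 shows that for every $k\ge2$ it bounds no lower width.

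\section{Background}

If $s_1\ge s_2\ge\dots$ are the singular values of $df_x$, then $|\Lambda^kdf_x|=s_1\cdots s_k$, and $\Dil_k(f)=\sup_x|\Lambda^kdf_x|$. This quantity is submultiplicative under composition. It vanishes where the rank is less than $k$, and
$$|\Lambda^kdf|\le|\Lambda^2df|^{k/2}.$$
For this reason our constructions only need to control 2-dilation.

We write $I=[0,1]$. We fix a smooth non-decreasing function $t\mapsto\st{t}$ which is 0 for $t\le0$ and 1 for $t\ge1$.

Let $A$ be a closed submanifold of a Riemannian manifold $V$ without boundary. We use the normal exponential map to write points near $A$ as $(p,u)$, with $p\in A$ and $u$ a normal vector.

\begin{lemma}\label{squeeze}
For every $\epsilon>0$ there are $r>0$ and a smooth family of maps $c_t:V\to V$, $t\in I$, such that $c_t(p,u)=(p,tu)$ for $|u|\le r$. Each $c_t$ is $(1+\epsilon)$-Lipschitz, moves points less than $\epsilon$, and is the identity outside a compact set. It is a diffeomorphism for $t>0$, and $c_1$ is the identity.
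\end{lemma}

\begin{proof}
On a tube of small radius $R$, the metric is as close as we like to the bundle metric defined by the normal connection. For $r\ll \epsilon R$, there is a smooth non-decreasing function $f(s)\le s$, with derivative at most $1+\epsilon/2$, which vanishes on $[0,r]$ and equals $s$ near $R$. Let $c_t$ move $u$ radially, changing its length to $t|u|+(1-t)f(|u|)$. This map is $(1+\epsilon/2)$-Lipschitz in the bundle metric.
\end{proof}

We call the maps $c_t$ \emph{squeezes} of $A$. If $A$ is framed, then a small tube is 2-bilipschitz to a product $A\times D$, where $D$ is an open disk of radius $r$. The graph of any smooth map $A\to D$ is the image of $A$ under a fiber-preserving diffeomorphism with compact support in $A\times D$.

The next lemma makes $A$ long, using the spirals of Nash \cite{N}.

\begin{lemma}\label{stretch}
Let $A\subset V$ be framed and let $\epsilon>0$. There is a compactly supported diffeomorphism $\psi$ of $V$ which is $(1+\epsilon)$-Lipschitz, moves points less than $\epsilon$, and has $|d\psi|<\epsilon$ at every point of $\psi^{-1}(A)$.
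\end{lemma}

\begin{proof}
Let $f:A\to\R$ be smooth. Choose squeezes $c_t$ of $A$. Let $h$ be a fiber-preserving diffeomorphism supported in $A\times D$ which carries $A$ to the graph $A'$ of $\frac r2e^{iNf}$. As $t\to0$, the diffeomorphism $\psi_f=c_th^{-1}$ tends in $C^1$ to $c_0h^{-1}=c_0$. So for any $N$ we can make its Lipschitz constant close to 1 and its displacement small. It restricts to the projection $A'\to A$. Along $A'$, the function $f\psi_f$ has derivative at most $4/(rN)$, which we can make as small as we like.

Do this in turn for the coordinate functions of an embedding of $A$ in a Euclidean space, each time pulling the function back to the current submanifold. Later steps increase earlier bounds only by factors close to 1. The composition maps a framed submanifold $A''$ onto $A$, with small derivative along $A''$. Precomposing with a squeeze $c_t$ of $A''$, for small $t>0$, makes the normal derivative small as well.
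\end{proof}

We also need one result from rational homotopy theory, but only in Section 5. Let $Z$ be a compact simply connected Riemannian manifold with boundary, with a Sullivan minimal model $m_Z:\mathcal{M}\to\Omega^*(Z)$. Fix norms on the spaces $\mathcal V_j$ of generators of degree $j$. The dilatation of a homomorphism $\varphi$ from $\mathcal M$ to the forms on an $n$-dimensional space is $\max_{j\le n}\|\varphi|_{\mathcal V_j}\|^{1/j}$, where forms carry the supremum norm.

\begin{reftheorem}
(Manin's shadowing principle, \cite[Section 4]{M2}) Let $P$ be a finite $n$-dimensional simplicial complex with the standard metric, and let $f:P\to Z$ be a map. If $f^*m_Z$ is homotopic to a homomorphism of dilatation at most $L$, then $f$ is homotopic to a $C(n,Z)(L+1)$-Lipschitz map.
\end{reftheorem}

\section{Crossing the cubes of a grid side by side}

Let $d\ge2$. Let $\Sigma\subset\R^d$ be the closed set of points having some coordinate within $1/10$ of an integer. It is a neighborhood of the $(d-1)$-skeleton of the unit grid. We write points of $\R^d$ as $(y',y_d)$ and call $y_d$ the height.

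Suppose that we want to lower a horizontal hyperplane from height $a$ to height $b$. We parametrize the hyperplane by $(\xi/N,z)$, where $\xi\in\R$, $z\in\R^{d-2}$, and $N$ exceeds the height. The next lemma gives a preliminary deformation, with parameter $t$. It has bounded derivative except where it has rank at most one. Once it is done, the hyperplane can be lowered by moving points only inside $\Sigma$.

\begin{lemma}\label{model}
For every integer $N\ge4$ there is a smooth map $\Gamma(\xi,z,a,b,t)\in\R^d$, defined for $0<b\le a<N-3$ and $t\in I$, with the following properties. The constant $C$ depends only on $d$.

1. $|\Gamma'-(\xi/N,z)|\le C$ and $b-C\le\Gamma_d\le a+C$. If $t=0$, then $\Gamma_d=a$.

2. At each point, either $|d\Gamma|\le C$, or else $t>0$ and $d\Gamma'=0$.

3. For fixed $\xi,z,b$, the path $a\mapsto\Gamma(\xi,z,a,b,1)$ is constant or lies in $\Sigma$.
\end{lemma}

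\begin{proof}
We work over the fundamental domain $(\xi,z)\in[0,N]\times[0,1]^{d-2}$ and start from the map
$$m(\xi,z,a)=\bigl(\st{\xi-a},\st{2z_1-1},\dots,\st{2z_{d-2}-1},a\bigr).$$
Let $B=(0,1)\times(0,1/2)^{d-2}$, and let $B'\subset B$ be a closed ball. Note that $m=(0,\dots,0,a)$ when $(\xi,z)\in B$ and $a\ge1$.

First we build a bubble. Let $Q=[0,2]\times[0,1]^{d-2}\times[0,1]$. The map $m$ takes $\partial Q$ into $\partial[0,1]^d$. Removing $\inte B'\times\{1\}$ from $\partial Q$ leaves a closed disk, and we let $\pi$ be a retraction of $Q$ onto that disk. The function $m\pi-m$ vanishes on the disk. So we can approximate it by a smooth function $\beta:\R^d\to\R^d$ such that:

\begin{itemize}
\item $\beta$ is supported in $\inte Q\cup(\inte B'\times(0,\infty))$;
\item $\beta$ is independent of $a$ for $a\ge1$;
\item $m+\beta$ maps $Q$ to within $1/20$ of $\partial[0,1]^d$.
\end{itemize}

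Next we build a tether, which holds the bubble at a fixed height as $a$ grows. Choose a smooth $\lambda:\R^{d-1}\to I$ which is supported in $B$ and equals 1 on $B'$. Put
$$T(\xi,z,a)=\lambda(\xi,z)\,(a-1)\,\st{20(a-1)}.$$

For integers $c\ge0$, write $\beta_c=\beta(\xi-c,z,a-c)$ and $T_c=T(\xi-c,z,a-c)$. With $R=t\st{\xi-b+3}$, we define
$$\Gamma=m-\st{2R}\sum_cT_c\,e_d+\st{2R-1}\sum_c\beta_c.$$
Both sums vanish near the boundary of the fundamental domain. So $\Gamma$ extends smoothly by the rule that translating $(\xi,z)$ by $(Nl,l')$ translates $\Gamma$ by $(l,l',0)$, for integral $l$ and $l'$. Because of the supports, at most two terms of each sum are non-zero near any point. If $c\le\xi<c+1\le a$, then only the terms of index $c$ can be non-zero.

We check property 1. Only the lower bound on $\Gamma_d$ needs comment. If $\st{2R}T_c\ne0$, then $b-3<\xi<c+1$. Since $T_c\le a-c-1$, we get $a-\st{2R}T_c\ge c+1>b-3$. The bubbles are bounded.

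We check property 2. The only unbounded term in $d\Gamma$ is a multiple of $d\bigl(\st{2R}\lambda(\xi-c,z)\bigr)$, occurring when $a>c+1$. At a point where this term is non-zero, we have $R>0$ and $(\xi-c,z)\in B$. So $t>0$, and $m'$ is locally constant. Moreover, either $d\st{2R}\ne0$ or $d\lambda\ne0$. In the first case $R<1/2$, and in the second $(\xi-c,z)\notin B'$. In both cases the bubble term vanishes nearby, so $d\Gamma'=0$.

We check property 3. The number $R$ does not depend on $a$. Suppose first that $R=1$, and let $c=\lfloor a\rfloor$.

If $\xi\ge c+2$, then $\Gamma=m$ has first coordinate 1.

If $c\le\xi\le c+2$, then $\Gamma=(m+\beta)(\xi-c,z,a-c)+ce_d$, which lies in $\Sigma$.

If $\xi<c$, let $i=\lfloor\xi\rfloor$. If $\beta_i=0$, then $\Gamma$ has first coordinate 0. Otherwise $\lambda(\xi-i,z)=1$, and $\Gamma$ is within $1/20$ of $(m+\beta)(\xi-i,z,1)+ie_d$. Again $\Gamma\in\Sigma$.

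Suppose now that $R<1$. Since $t=1$, we have $\xi<b-2$. So $a>i+2$ along the whole path, where $i=\lfloor\xi\rfloor$, and the bubble term $\st{2R-1}\beta_i$ does not depend on $a$. If it is zero, then $\Gamma$ has first coordinate 0. If not, then $\st{2R}=1$ and $T_i=a-i-1$. In that case $\Gamma=(i+1)e_d+\st{2R-1}\beta_i$ is constant.
\end{proof}

\section{Cutting off a homotopy in codimension two}

The induction needs a way to say that a homotopy sweeps out at most $d$ dimensions. Let $\kappa$ be a smooth map from $\R^M$ to a Euclidean space. We will measure dilations after composing with $\kappa$. A box is a product of open intervals. Let $U_d(\kappa)\subset\R^M$ be the union of the boxes on which $\kappa$ is a function of at most $d$ of the coordinates. The \emph{track} of a point $x$ under a homotopy $H$ is the path $t\mapsto H_t(x)$.

\begin{prop}\label{main}
Let $1\le d\le M$, let $A\subset V$ be framed, and let $H:V\times I\to\R^M$ be smooth. Suppose there is a closed set $W\subset V$ such that the tracks of points in $W$ lie in $U_d(\kappa)$ and all other tracks are constant. Then for every $\epsilon>0$ there are a smooth map $y:V\to\R^M$ and a compactly supported diffeomorphism $h$ of $V$ with these properties.

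a. $y=H_0$ outside a compact set, and each $y(x)$ is within $\epsilon$ of the track of $x$.

b. $|y-H_1|<\epsilon$ on $h(A)$.

c. $\Dil_2(\kappa y)\le\Dil_2(\kappa H_0)+\epsilon$.
\end{prop}

\begin{proof}
We induct on $d$, with all the other data arbitrary. We may replace $V$ by a relatively compact neighborhood of $A$, so that $H$ and its derivatives are bounded.

\vskip5pt
{\bf Reduction to one coordinate}
\vskip5pt

Call a homotopy \emph{elementary} if $H_t=H_0\pm tve_i$ for a smooth function $v\ge0$, and the tracks over $\supp v$ lie in a single box on which $\kappa$ depends on at most $d$ coordinates. We claim that it suffices to treat elementary homotopies. In this step we use the supremum norm on $\R^M$.

Choose $\delta\ll\epsilon$ so that the cube of radius $10\delta$ around any point of the compact set $H((W\cap\overline V)\times I)$ lies in such a box. Divide $I$ into intervals $[t,t']$ on which $\Delta=H_{t'}-H_t$ has norm at most $\delta$. Take a finite partition of unity $f_j$ on $\overline V$ such that each $H_t$ varies by at most $\delta$ on each $\supp f_j$. If $\supp f_j$ misses $W$, then $f_j\Delta=0$. We pass from $H_t$ to $H_{t'}$ as follows: for each remaining $j$ and each $i$, add $f_j(\Delta_i+\delta)e_i$, and then subtract $\delta f_je_i$. During these moves the map stays within $2\delta$ of $H_t$. In particular, over $\supp f_j$ it stays within $3\delta$ of a single point of $H((W\cap\overline V)\times I)$.

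This gives a chain $H_0=P_0,P_1,\dots,P_l=H_1$ of elementary homotopies. Each remains elementary if we change its starting map by less than $\delta$ and keep its increment.

Start with $y_0=H_0$ and $A_0=A$. Suppose that $|y_j-P_j|\le j\delta/(2l)$ on a framed submanifold $A_j$. On the neighborhood of $A_j$ where $|y_j-P_j|<\delta$, apply the elementary case to $y_j+t(P_{j+1}-P_j)$, with error $\delta/(2l)$. We obtain $y_{j+1}$ and $A_{j+1}=h_j(A_j)$. The last map $y_l$ is within $4\delta$ of the tracks of $H$, and it is within $\delta$ of $H_1$ on $A_l$. The dilation has grown by less than $\delta$. This proves the claim.

So let $H$ be elementary, with box $O$. Let $J$ be a set of $d$ coordinates which determine $\kappa$ on $O$. If $i\notin J$ or $d=1$, we take $y=H_0\pm fve_i$, where $f:V\to I$ has compact support and equals 1 near $A$. In the first case $\kappa y=\kappa H_0$. In the second, $\kappa y$ has rank at most one on $\supp v$. This starts the induction.

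From now on $d\geq2$. After permuting, reflecting and translating coordinates, we have $J=\{1,\dots,d\}$ and $H_t=H_0-tve_d$, and the $d$-th coordinate of $H$ lies in an interval $(0,a_0)$.

\vskip5pt
{\bf A long helix}
\vskip5pt

Fix a small $\eta>0$. Take a diffeomorphism $\psi$ from Lemma \ref{stretch}, let $A'=\psi^{-1}(A)$, and let $c_0$ be a squeeze of $A'$ with $t=0$. Put
$$y^0=H_0\psi c_0,\qquad v^0=v\psi c_0.$$
We can arrange that these are within $\epsilon/10$ of $H_0$ and $v$, and that $\Dil_2(\kappa y^0)\le\Dil_2(\kappa H_0)+\epsilon/2$. On a tube $A'\times D$ they depend only on $p\in A'$, and we can arrange that $|dy^0|,|dv^0|\le\eta$ there.

Let $\mathcal S_p$ be the segment from $y^0(p)$ to $y^0(p)-v^0(p)e_d$. Choose a smooth $\mu:A'\to I$ which equals 1 on the support of $v^0|_{A'}$, and such that $\mathcal S_p\subset O$ for $p\in\supp\mu$.

Now we introduce the grid size $\sigma$, which will tend to zero. Set
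$$w=\sigma^{3/4},\qquad\rho=\sigma^{1/2},\qquad N=\lceil a_0/\sigma\rceil+4.$$
Below, $C$ depends only on $d$. The constants in $O(\cdot)$ and $o(\cdot)$ may depend on everything chosen before $\sigma$.

Let $\gamma$ be a smooth embedded closed curve which winds back and forth across $D$, with strands about $10\rho$ apart and curvature at most $1/(2\rho)$. Its length $\ell$ obeys $1/\ell=O(\rho)$. We parametrize it periodically by arc length $\tau\in\R$, with unit normal $\mathbf n$. Its $\rho$-neighborhood is an embedded strip in $D$. Let $s=4w/\ell=O(\sigma^{5/4})$. Let $\mathcal E\subset A'\times D$ be the open set of $(p,u)$ which can be written as
$$u=\gamma(\tau)+\nu\mathbf n(\tau),\qquad y^0_1(p)=s\tau+\omega,\qquad|\nu|<\rho,\quad|\omega|<w.$$
The first equation determines $\nu$, and it determines $s\tau$ modulo $4w$. So $\tau,\nu,\omega$ are well-defined smooth real functions on $\mathcal E$. They obey $|d\tau|,|d\nu|=O(1)$ and $|d\omega|\le\eta+o(1)$. The set $A''=\{\nu=\omega=0\}$ is the graph of $\gamma(y^0_1/s)$. It is therefore the image of $A$ under a compactly supported diffeomorphism.

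Fix a smooth $f:\R\to I$ which is supported in $[-1/2,1/2]$ and equals 1 on $[-1/4,1/4]$. On $\mathcal E$ we define
$$\theta=2\mu(p)f(\nu/\rho)f(\omega/w),$$
$$\xi=\frac{Ns\tau}{\sigma},\qquad z=\frac{(y^0_2,\dots,y^0_{d-1})}{\sigma},\qquad a=\frac{y^0_d}{\sigma},\qquad b=\frac{y^0_d-v^0}{\sigma}.$$
The function $\theta$ has compact support in $\mathcal E$. Since $Ns$, $\sigma/w$ and $w/\rho$ all tend to zero,
\begin{equation}\label{grad}
\sigma\bigl(|d\xi|+|dz|+|da|+|db|+|d\theta|\bigr)+w|d\theta|\le C\eta+o(1).
\end{equation}

\vskip5pt
{\bf Crossing the $d$-cubes}
\vskip5pt

Fix a smooth function $\R\to\R$ which commutes with integer translations and vanishes on $[-1/4,1/4]$. Let $S:\R^d\to\R^d$ apply it to each coordinate. Near any point of $\Sigma$, the map $S$ depends on at most $d-1$ coordinates. Define $F:\R^M\times\R^d\times\R\to\R^M$ by letting $F(y,\tilde y,\theta)$ be $y$ with its first $d$ coordinates $y_J$ replaced by
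$$(1-\st\theta)\,y_J+\st\theta\,\sigma S(\tilde y).$$
Using Lemma \ref{model}, define a homotopy on $\mathcal E$ by
$$H'_t=\Bigl(y^0,\ \Gamma\bigl(\xi,z,(1-t)a+tb,\,b,\st{\theta-1}\bigr),\ \theta\Bigr).$$
Let $y^1=FH'_0$ on $\mathcal E$, and $y^1=y^0$ elsewhere. This map is smooth.

We have $\sigma\xi/N=y^0_1-\omega$. So property 1 of Lemma \ref{model} shows that
\begin{equation}\label{close}
FH'_t(p,u)\text{ is within }Cw\text{ of }\mathcal S_p.
\end{equation}
In particular, for small $\sigma$ it lies in $O$ whenever $p\in\supp\mu$.

We claim that at each point of $\supp\theta$, either $dy^1_J$ has rank at most one, or
\begin{equation}\label{small}
|dy^1_J|\le C\eta+o(1).
\end{equation}
If $\theta\le1$, then the last argument of $\Gamma$ is 0. So $|d\Gamma|\le C$ and $|\sigma S(\Gamma)-y^0_J|\le Cw$, and \eqref{small} follows from \eqref{grad}. If $\theta>1$, then $y^1_J=\sigma S(\Gamma)$ nearby. By property 2, either $|d\Gamma|\le C$ and \eqref{small} follows from \eqref{grad}, or the first $d-1$ coordinates of $y^1_J$ have zero derivative. This proves the claim.

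On $O$, the map $\kappa$ depends only on the coordinates in $J$. Its derivative is bounded near the image of $H$, independently of $\eta$ and $\sigma$. So we can choose $\eta$, and then $\sigma$, so that
$$\Dil_2(\kappa y^1)\le\Dil_2(\kappa H_0)+\epsilon/2$$
and $Cw<\epsilon/10$. We now fix $\sigma$.

\vskip5pt
{\bf The rest of the homotopy}
\vskip5pt

Let $V'=\{|\nu|<\rho/4,\ |\omega|<w/4\}$, a neighborhood of $A''$. At a point of $V'$, either $v^0=0$ or $\theta=2$. In both cases property 1 gives
\begin{equation}\label{end}
|FH'_1-(y^0-v^0e_d)|\le Cw.
\end{equation}

Let $W'$ be the closure in $V'$ of the set of points whose track under $H'$ is not constant. At a point with non-constant track, $a\neq b$, so $\theta=2$. By property 3, the middle component of its track lies in $\Sigma$. Both conditions are closed, so they hold on $W'$. Near a point of $H'(W'\times I)$, we have $\st\theta=1$ and $F$ takes values in $O$. There $\kappa F$ is a function of $S(\tilde y)$ alone, and so of at most $d-1$ coordinates. Hence
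$$H'(W'\times I)\subset U_{d-1}(\kappa F).$$

We apply the inductive hypothesis to $A''\subset V'$, $H'$ and $\kappa F$, with a very small error, and get $y'$ and $h'$. Let $y=Fy'$ on $V'$ and $y=y^1$ elsewhere. Let $h$ be the diffeomorphism carrying $A$ to $A''$, followed by $h'$. Property c holds by construction. Properties a and b follow from \eqref{close}, \eqref{end}, and the uniform continuity of $F$ on bounded sets.
\end{proof}

\begin{proof}[Proof of the Cutoff Theorem]
First let $A$ be one framed submanifold. Choose squeezes $c_t$ of $A$ with error much less than $\epsilon$, and with tube $A\times D$. Embed $A$ in some $\R^{M-1}$, and let $\pi$ be a smooth retraction of a neighborhood onto $A$.

Take $\psi$ from Lemma \ref{stretch} with a small error $\eta$. Let $V$ be a neighborhood of $A'=\psi^{-1}(A)$ on which $|d\psi|<\eta$ and $\psi=(\psi_1,\psi_2)$ takes values in $A\times D$. Apply Proposition \ref{main} to $A'\subset V$, with $\kappa$ the identity, $d=M$, $H_t=(\psi_1,t)$, and error $\eta^2$. We get $h$ and a map $y=(y',y_M)$ with $\Dil_2(y)=O(\eta^2)$. For small $t>0$, define on $V$
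$$\phi=(\pi y',\ t\,\psi_2h^{-1})\in A\times D,\qquad\chi=\st{3y_M-1}.$$
Outside a compact subset of $V$, these agree with $c_t\psi$ and 0, and we use those formulas to extend them to $X$.

The map $\phi$ is close to the identity. We have $\phi^{-1}(A)=h(A')$, and $\chi=1$ near this set. On the compact subset, $(\phi,\chi)$ converges in $C^1$ to a fixed smooth function of $y$ as $t\to0$. So its 2-dilation there is less than $\epsilon$, if first $\eta$ and then $t$ are small. Elsewhere $\phi=c_t\psi$ has Lipschitz constant close to 1.

Apart from the thinness of $\phi^{-1}(A)$, the conclusions of the theorem survive $C^1$-small changes of $\phi$. So we may always make $\phi$ transverse to any finite list of framed submanifolds. Their preimages are then framed.

It remains to treat a finite union $A_1\cup\dots\cup A_l$ of framed submanifolds. Suppose that $(\phi_1,\chi_1)$ works for the union of the first $l-1$, and that $\phi_1$ is transverse to $A_l$. Take $(\phi_2,\chi_2)$ for $\phi_1^{-1}(A_l)$, with a much smaller error. Set
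$$\phi=\phi_1\phi_2,\qquad 1-\chi=(1-\chi_1\phi_2)(1-\chi_2),$$
where $\chi_1\phi_2$ denotes composition. Then $\chi=1$ near the preimage of the union. The pair $(\phi,\chi)$ is a fixed smooth function of $(\phi_2,\chi_2)$, so its 2-dilation is small on $\supp\chi_2$. Off this set it equals $(\phi_1,\chi_1)\circ\phi_2$, and the strict bounds for $(\phi_1,\chi_1)$ persist. A last perturbation makes the preimage thin.
\end{proof}

\section{Collapsing a subcomplex of the target}

We first use the Cutoff Theorem to steer a copy of $X$ over a singular set in $X\times I$.

\begin{prop}\label{avoid}
Let $M\subset X\times[0,1)$ be a compact set whose projection $A$ to $X$ is thin. Let $U$ be an open neighborhood of $M$ in $X\times I$, and let $\delta>0$. There is a smooth map $\Phi=(\phi,\tau):X\to X\times I$ with these properties.

1. $\phi$ moves each point less than $\delta$, and $\Dil_2(\phi)<1+\delta$.

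2. Each segment $\{\phi(x)\}\times[\tau(x),1]$ misses $M$.

3. $\Phi$ has 2-dilation less than $\delta$ on the set where $\tau>0$ and $\Phi\notin U$.
\end{prop}

\begin{proof}
Let $t_i=i/N$, and let $A_i\subset A$ be the projection of $M\cap(X\times[t_{i-1},t_i])$. For large $N$, each $A_i\times[t_{i-1},t_i]$ lies in $U$. We construct maps $\Phi_i=(\phi_i,\tau_i):X\to X\times[0,t_i]$ which obey 1 and 3, such that $\phi_i^{-1}(A)$ is thin and
\begin{equation}\label{seg}
\{\phi_i(x)\}\times[\tau_i(x),t_i)\text{ misses }M\text{ for all }x.
\end{equation}
We begin with $\Phi_0(x)=(x,0)$. The map $\Phi_N$ will prove the proposition.

Given $\Phi_{i-1}$, apply the Cutoff Theorem to $\phi_{i-1}^{-1}(A)$ with a very small error, to get $(\phi',\chi)$. Let $\phi_i=\phi_{i-1}\phi'$. Choose a smooth $f:X\to I$ which equals 1 on $\phi_i^{-1}(A_i)$, and is supported where $\chi=1$ and $\{\phi_i(x)\}\times[t_{i-1},t_i]\subset U$. Set
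$$\tau_i=(1-\chi)(\tau_{i-1}\circ\phi')+\chi\,t_{i-1}+f/N.$$

If $\tau_i(x)<t_i$, then $f(x)<1$. So $\phi_i(x)\notin A_i$, and the part of the segment \eqref{seg} at heights at least $t_{i-1}$ misses $M$. The rest misses $M$ by induction, because $\tau_i\ge\tau_{i-1}\circ\phi'$.

Property 1 and thinness are clear. For property 3, note that $\Phi_i\in U$ where $f>0$. Where $f=0$ we have $df=0$, so $\Phi_i$ agrees to first order with a fixed smooth function of $(\phi',\chi)$. Its 2-dilation is therefore small at such points of $\supp\chi$. Off $\supp\chi$ we have $\Phi_i=\Phi_{i-1}\phi'$, and the strict bound for $\Phi_{i-1}$ persists.
\end{proof}

\begin{thmone}
Let $Y$ be a Riemannian manifold without boundary. If $K\subset Y$ is simply connected and $\dim K<k$, then $\Dil_k(\alpha)=\Dil_k(q\alpha)$ for every $\alpha\in[X,Y]$.
\end{thmone}

\begin{proof}
Composing with $q$ shows that $\Dil_k(q\alpha)\le\Dil_k(\alpha)$. For the other inequality we may assume that $k\le\dim Y$.

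Each simplex of $K$ lies in an embedded sphere $K_j$ of dimension less than $k$. Let $c^j$ be a squeeze of $K_j$ with $t=0$. It has rank less than $k$ on a neighborhood of $K_j$. We choose these squeezes in order, making the later ones so small that $c^{j+1}\cdots c^l$ keeps $K_j$ inside that neighborhood. The composition $c=c^1\cdots c^l$ is homotopic to the identity, and its Lipschitz constant is as close to 1 as we like. It has rank less than $k$ on an open regular neighborhood $\mathcal N$ of $K$. This neighborhood is connected and simply connected.

Let $g$ be a smooth map in $q\alpha$, and let $X_g$ be the compact set $g^{-1}(Y\setminus\mathcal N)$. We will prove that
\begin{equation}\label{key}
\Dil_k(\alpha)\le\Dil_k(c)\,\sup_{X_g}|\Lambda^kdg|,
\end{equation}
where an empty supremum is 0. This implies the theorem.

Let $f\in\alpha$, and let $\overline G:X\times I\to Y/K$ be a homotopy from $g$ to $qf$ which is stationary near time 0. Take a smooth triangulation of $X$. Subdivide $X\times I$ linearly, so finely that every simplex whose image contains the point $K/K$ is mapped into $\mathcal N/K$. Let $P$ be the subcomplex consisting of $X\times\{1\}$ and the simplices whose images miss $K/K$. On $P$ we have a map $G$ to $Y$, given by $f$ and by $\overline G$.

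If a simplex is not in $P$, then $G$ sends its faces in $P$ to $\mathcal N$. Since $\mathcal N$ is simply connected, we can extend $G$ over the remaining simplices of dimension at most two, with values in $\mathcal N$. We extend over the higher ones, in order of dimension, by radial projection from their barycenters. The result is continuous off a compact polyhedron $M$, which is disjoint from $P$ and meets each simplex in codimension at least three. The set $U=(X\times I)\setminus P$ is a neighborhood of $M$, and $G(U\setminus M)\subset\mathcal N$.

The projection of $M$ to $X$ is a finite union of smooth simplices of dimension at most $n-2$. Each lies in an embedded $(n-2)$-sphere with trivial normal bundle. So the projection is thin.

Near $X_g\times\{0\}$ we have $G(x,t)=g(x)$. We replace $G$ by a fine smooth approximation on $(X\times I)\setminus M$, without changing it near this set. Then $G(\cdot,1)$ is still in $\alpha$. Also $G$ still takes values in $\mathcal N$ on $U$ and on $(X\setminus X_g)\times\{0\}$, wherever it is defined.

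Take $\Phi$ from Proposition \ref{avoid}, and consider the smooth map $cG\Phi:X\to Y$. Sliding up the vertical segments homotopes it to $cG(\phi,1)$, which is in $\alpha$ when $\delta$ is small. We estimate its $k$-dilation in three cases.

Where $\Phi\in U$, its rank is less than $k$.

Where $\Phi\in P$ and $\tau>0$, its $k$-dilation is at most $\delta^{k/2}\sup_P|d(cG)|^k$. The supremum is finite and does not depend on $\delta$.

Where $\tau=0$, we have $d\tau=0$. There the $k$-dilation is at most $(1+\delta)^{k/2}$ times the right side of \eqref{key}.

Letting $\delta\to0$ proves \eqref{key}.
\end{proof}

\section{From $k$-dilation to Lipschitz constants}

Now $Y$ is compact and simply connected. The complex $K$ is a point if $k=2$ and the $(k-1)$-skeleton if $k\ge3$. In both cases $K$ is simply connected and $Y/K$ is $(k-1)$-connected. If $Y$ has a boundary, we push $K$ into the interior along a collar and apply Section 4 to the interior. Let $Z$ be a compact Riemannian manifold with boundary, with a homotopy equivalence $e:Z\to(\inte Y)/K$. We use $e$ to regard $q\alpha$ as a class of maps to $Z$.

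\begin{thmtwo}
There is a constant $C=C(X,Y)$ such that every class $\alpha\in[X,Y]$ obeys
$$C^{-1}\Dil_k(\alpha)^{1/k}\le \Lip(q\alpha)\le C\bigl(\Dil_k(\alpha)^{1/k}+1\bigr).$$
\end{thmtwo}

\begin{proof}
Fix one choice of $c$ and $\mathcal N$ as in Section 4. We may take $e$ to be smooth. Its derivative is bounded on the compact set $e^{-1}(Y\setminus\mathcal N)$. If $g:X\to Z$ is a smooth $L$-Lipschitz map in $q\alpha$, then \eqref{key} applied to $eg$ gives $\Dil_k(\alpha)\le CL^k$. This is the first inequality.

For the second, choose a smooth map $j:Y\to Z$ with $ej\simeq q$. Let $f\in\alpha$ have $\Dil_k(f)\le L^k$. Then $\Dil_i(jf)\le CL^i$ for all $i\ge k$. Since $Z$ is $(k-1)$-connected, the generators of its minimal model have degree at least $k$. So $(jf)^*m_Z$ has dilatation at most $CL$. We triangulate $X$ and apply the shadowing principle. It shows that $jf$ is homotopic to a $C(L+1)$-Lipschitz map, which we can smooth at the cost of a constant factor.
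\end{proof}

The proof shows how the constants depend on the domain. The constant in the first inequality does not depend on $X$ at all. If $X$ has a smooth triangulation whose simplices are $B$-bilipschitz to equilateral ones of side $r$, then rescaling gives $\Lip(q\alpha)\le C(n,B,Y)(\Dil_k(\alpha)^{1/k}+r^{-1})$.

\begin{proof}[Proof of the Corollary]
If $q\alpha$ has finite order $N$, then $\Lip(qN\alpha)=0$, and so $\Dil_k(N\alpha)=0$. Conversely, suppose that $\Dil_k(N\alpha)=0$ for some $N\neq0$. Precomposing with self-maps of $S^n$ shows that all multiples of $N\alpha$ have $\Dil_k=0$. By Theorem 2, their images in $\pi_n(Z)$ have bounded Lipschitz constants. By the Arzel\`a--Ascoli theorem, there are only finitely many such classes. So $q\alpha$ has finite order.
\end{proof}

\section{Application to ellipses and Uryson width}

\begin{thmthree}
Given $L>0$ and a class in $[X,S^n]$, for all small $\epsilon$ the class contains a map $X\to E(\epsilon,L)$ with 2-dilation less than 1. Moreover, $X$ has a metric $g$ with $UW_{n-2}(X,g)\ge L/4$ in which no surface has more area than in the original metric.
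\end{thmthree}

\begin{proof}
View $S^n$ as the unit sphere in $\R^2\times\R^{n-1}$. Choose a smooth map $f=(f_1,f_2)$ in the class such that 0 is a regular value of $f_1$. Then $A=f_1^{-1}(0)$ is framed. Take $(\phi,\chi)$ from the Cutoff Theorem, with error $\delta$.

Let $b(v)=1-\st{4|v|^2}$ for $v\in\R^{n-1}$, and define
$$\Xi(u,v)=\frac{\bigl(b(v)\,u/|u|,\ v\bigr)}{\sqrt{b(v)^2+|v|^2}}\in S^n.$$
This map is smooth on the set where $u\ne0$ or $|v|>1/2$. Its second component depends only on $v$. On $S^n$ it never takes a point to its antipode, so there it is homotopic to the identity. Put
$$F=(F_1,F_2)=\Xi\bigl(f_1\phi,\ \chi\cdot f_2\phi\bigr).$$
Where $f_1\phi=0$, we have $\chi=1$ and $|f_2\phi|=1$. So $F$ is well defined, and it stays so as we deform $\chi$ linearly to 1. Hence $F\simeq\Xi f\phi\simeq f$.

The component $F_2$ is a fixed smooth function of $(\phi,\chi)$, and it is constant off $\supp\chi$. So $\Dil_2(F_2)<L^{-2}$ for small $\delta$. The map $(\epsilon F_1,LF_2)$ takes $X$ to $E(\epsilon,L)$. As $\epsilon\to0$, its 2-dilation tends to $L^2\Dil_2(F_2)<1$. This proves the first statement.

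For the second, start from a map $f$ of mod 2 degree one. Let $g$ be the pullback of the metric of $E(\epsilon,L)$, plus a small multiple of the original metric. If the multiple is small enough, then areas in $g$ are at most the original ones. Also, $F_2$ is $L^{-1}$-Lipschitz for $g$.

Suppose that $\pi$ maps $X$ to an $(n-2)$-dimensional polyhedron, with fibers of $g$-diameter less than $L/4$. Subdivide the polyhedron so that the preimage of each open star has diameter less than $L/4$. Send each vertex to the value of $F_2$ at a point in the preimage of its star, or to 0 if there is none, and extend linearly. Composing with $\pi$ gives a map within $1/4$ of $F_2$, whose image has measure zero in $\R^{n-1}$. After a small translation we get $v:X\to\R^{n-1}\setminus\{0\}$ with $|v-F_2|<1/2$.

In $\R^{n+1}\setminus\{0\}$, straight lines give homotopies from $F$ to $(F_1,v)$, then to $(0,v)$, and then to the constant map $(e_1,0)$. This is impossible, since $F$ has mod 2 degree one. So $UW_{n-2}(X,g)\ge L/4$.
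\end{proof}

\end{document}
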